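\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\def\A{{\cal A}}
\def\H{{\cal H}}
\def\O{{\cal O}}
\def\D{\Delta}
\def\Om{\Omega}
\def\om{\omega}
\def\f{\varphi}
\def\s{\sigma}
\def\e{\varepsilon}
\def\R{\mathbb R}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}

\begin{document}

\title{\bf The Bekenstein Bound for Arbitrary States\\ in Conformal Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Bekenstein bound without assuming that the state is localized. In every local M\"obius covariant net, the entropy of an arbitrary normal state relative to the vacuum, on an interval of length $2R$, is at most $2\pi R$ times the mean energy. The same holds for double cones of radius $R$ in every theory obeying Huygens' principle, for instance the free electromagnetic field. No nuclearity condition or stress-energy tensor is needed, and there may be infinitely many particle species. The proof compares the modular operators of two half-lines after both have been perturbed by local observables. We also show that vacuum relative entropy is superadditive over disjoint intervals. As corollaries we obtain Bekenstein's limit on communication for chiral channels, a logarithmic Sobolev inequality for the conformal Hamiltonian, and a strong data processing inequality.
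\end{abstract}

\section{Introduction}

A system of given size and energy should not be able to hold arbitrarily much information. Bekenstein \cite{Be1} gave this expectation the quantitative form
\[
S\leq 2\pi RE\ ,
\]
with $R$ the radius of the system, $E$ its energy and $S$ its entropy. In Quantum Field Theory the left hand side needs an interpretation, since local algebras are of type $III$ and carry no von Neumann entropy. A well defined substitute is Araki's relative entropy $S_{\O}(\f)$ between the restrictions of a state $\f$ and of the vacuum $\om$ to the algebra of a region $\O$. It measures how well an observer in $\O$ can tell $\f$ from the vacuum.

Two versions of the bound are available. In the first, due to Casini \cite{C}, one compares the vacuum-subtracted entropy with the vacuum-subtracted {\em modular energy}, and the inequality becomes the positivity of $S_{\O}(\f)$; see also \cite{BC}. This sets no upper limit on $S_{\O}(\f)$, because a state may be less entangled than the vacuum.

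The second version is a theorem of Longo \cite{L}: in any local theory $S_{\O}(\f)\leq 2\pi RE$, provided that $\f$ is {\em localized} in $\O$, i.e.\ agrees with the vacuum on the causal complement. Hollands and Longo \cite{HoL} extended it, with correction terms, to approximately localized charged states. Localization is a severe restriction. For instance no state with bounded energy spectrum, other than the vacuum, is localized.

This leaves the following problem. {\em Does the bound hold when only the observer is confined, and the state is arbitrary?} That is the situation in communication, where a receiver listens for a time $\tau$ to a signal that may last much longer. Bekenstein \cite{Be2} proposed that at most $\pi E\tau$ nats can be received. Bousso \cite{Bou} argued on physical grounds for a limit of this order at null infinity, and Hayden and Wang \cite{HW} examined, for a specific free field channel, which capacities obey a Bekenstein bound when only the receiver is confined. To our knowledge no model independent bound on $S_{\O}(\f)$ by the energy alone was known for non-localized states, even in chiral conformal QFT.

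We settle the problem, with Bekenstein's constant, for all chiral conformal theories and for all theories obeying Huygens' principle. Let $\A$ be a local M\"obius covariant net, $H$ the generator of translations, and $I\subset\R$ an interval of length $d_I=2R$. We shall prove that
\begin{equation}\label{main}
S_I(\f)\leq \pi d_I\,\f(H)=2\pi R\,\f(H)
\end{equation}
for {\em every} normal state $\f$. The same inequality holds for double cones of radius $R$ in the free Maxwell theory, and for free massless scalar fields in odd space dimension $d\geq 3$. Some hypothesis beyond locality is unavoidable: for the massless scalar field in two space dimensions the bound fails with any constant.

Our argument resembles an idea of Buchholz, D'Antoni and Longo \cite{BDL}. They attach to an inclusion $N\subset M$ the contractions
\[
T_{M,N}(\lambda)=\D_M^{\lambda}\D_N^{-\lambda},\qquad 0\leq\lambda\leq 1/2\ ,
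\]
and observe that, when $N$ is a translate of $M$, Borchers' commutation relations turn $T_{M,N}(\lambda)$ into a function of the Hamiltonian. Abstract information on $T$ thereby becomes an energy estimate. For two half-lines, the bound $\|T\|\leq 1$ expresses nothing more than $H\geq 0$. We perturb both modular operators by arbitrary observables localized between the two endpoints, and show that {\em the perturbed $T$ operator is still a contraction}. Taking logarithms we find
\begin{equation}\label{main2}
h\leq \pi d_I H+c_I(h),\qquad h=h^*\in\A(I)\ ,
\end{equation}
where $c_I(h)\leq\log\om(e^h)$ is the logarithm of Araki's relative partition function. The Legendre transform of \eqref{main2} is \eqref{main}.

The perturbed operator stays a contraction for a reason that is special to propagation without dispersion. If the modular dynamics of a half-line is perturbed inside an interval, the new equilibrium state is {\em exactly} the vacuum on the far side of that interval, however strong the perturbation. The same fact shows that partition functions of disjoint perturbations factorize, and this gives our second result:
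\begin{equation}\label{main3}
S_{I_1}(\f)+\dots+S_{I_n}(\f)\leq S_I(\f)
\end{equation}
for disjoint, possibly adjacent, subintervals $I_j$ of $I$. Superadditivity is familiar when the reference state is a product state, and its strong form holds for cuts of a null plane, where the vacuum is a Markov state \cite{CTT}. For intervals on a single light ray the vacuum has neither property.

Diffeomorphism covariant nets are now known to satisfy the trace class condition \cite{HT}. We use no property of this kind, and our results apply, for example, to infinitely many independent currents.

The plan is the following. Section \ref{pert} collects what we need on perturbed modular operators. Section \ref{add} proves the factorization of partition functions, and Section \ref{ineq} the operator inequality, both in an abstract setting. Section \ref{nets} treats conformal nets. There we also bound the entropy by the conformal Hamiltonian and, using a theorem of Ceyhan and Faulkner \cite{CF}, show that it contracts under restriction to a subinterval. Section \ref{info} draws the consequences for communication, and Section \ref{Mink} deals with Minkowski spacetime.

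\section{Perturbed modular operators}\label{pert}

Throughout, $\Om$ is a unit vector in a Hilbert space $\H$ and $\om=(\Om,\cdot\,\Om)$. If $\Om$ is separating for a von Neumann algebra $B$, and $\f$ is a normal state on an algebra containing $B$, we write
\[
S_B(\f)\equiv S(\f|_B\,\|\,\om|_B)\in[0,\infty]
\]
for Araki's relative entropy. For density matrices this is ${\rm Tr}\,\rho_\f(\log\rho_\f-\log\rho_\om)$. It is convex and weakly lower semicontinuous in $\f$, and it increases with $B$ \cite{OP}.

Let $\Om$ be cyclic and separating for $M$, with modular operator $\D_M$ and modular group $\s_t={\rm Ad}\,\D_M^{it}$. Let $h=h^*\in M$. We use the following facts from Araki's perturbation theory \cite{A}; see \cite[Sect.~5]{DJP} and \cite[Ch.~12]{OP}.

\medskip

\noindent (P1) $\Om$ is in the domain of $e^{(\log\D_M+h)/2}$. Put
\[
c_M(h)\equiv\log\|e^{(\log\D_M+h)/2}\Om\|^2,\qquad \D_{M,h}\equiv e^{\log\D_M+h-c_M(h)}\ .
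\]
The unit vector $\Psi=\D_{M,h}^{1/2}\Om$ is cyclic and separating for $M$; we denote by $\om_h$ the state that it defines on $M$. The closure of the map $x\Om\mapsto x^*\Psi$, $x\in M$, has modulus $\D_{M,h}^{1/2}$.

\medskip

\noindent (P2) The modular group of $\om_h$ is $\s^h_t={\rm Ad}\,\Gamma_t(h)\circ\s_t$, where
\begin{equation}\label{dyson}
\Gamma_t(h)\equiv e^{it(\log\D_M+h)}\D_M^{-it}
=\sum_{n=0}^\infty i^n\int_0^t\!{\rm d}t_1\cdots\int_0^{t_{n-1}}\!{\rm d}t_n\,\s_{t_n}(h)\cdots\s_{t_1}(h)\ .
\end{equation}

\noindent (P3) Successive perturbations add. In particular, if $\D_\Psi$ is the modular operator of $(M,\Psi)$ and $k=k^*\in M$, then
\[
c_M(h+k)=c_M(h)+\log\|e^{(\log\D_\Psi+k)/2}\Psi\|^2\ .
\]

\noindent (P4) With $\f$ ranging over the normal states and $h$ over the selfadjoint elements of $M$,
\[
c_M(h)=\sup_\f\{\f(h)-S_M(\f)\},\qquad S_M(\f)=\sup_h\{\f(h)-c_M(h)\}\ .
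\]

The second formula in (P4) is due to Petz \cite{P}. For a general, not necessarily faithful, $\f$ it follows from the first by convex duality, since $S_M$ is convex and lower semicontinuous.

For a von Neumann subalgebra $B\subset M$ we define $c_B$ in the GNS representation of $\om|_B$. By (P4) and the monotonicity of relative entropy,
\begin{equation}\label{mono}
c_M(h)\leq c_B(h)\leq\log\om(e^h),\qquad h=h^*\in B\ .
\end{equation}
The last inequality is the first one applied to the abelian algebra generated by $h$.

\section{An additivity formula for half-sided modular inclusions}\label{add}

Let $(M,\Om)$ be as above and $N\subset M$ a von Neumann subalgebra. We call $N\subset M$ a {\em mixing half-sided inclusion} if, for one choice of the sign $\e=\pm1$,
\[
\s_t(N)\subset N\quad\text{for }\e t\geq0,\qquad\quad \s_t(x)\to\om(x)1\quad\text{weakly as }\e t\to\infty,\ x\in N\ .
\]
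The first condition is Wiesbrock's \cite{W}. The argument for part $(b)$ below is of the kind used in the theory of return to equilibrium \cite{R}, but here it needs no smallness assumption on the perturbation.

\begin{Prop}\label{shadow}
Let $N\subset M$ be a mixing half-sided inclusion and $h=h^*\in N'\cap M$. Then:
\begin{itemize}
\item[$(a)$] $\s^h_t(x)=\s_t(x)$ for $x\in N$ and $\e t\geq 0$;
\item[$(b)$] $\om_h|_N=\om|_N$;
\item[$(c)$] $c_M(h+k)=c_M(h)+c_M(k)$ for every $k=k^*\in N$.
\end{itemize}
\end{Prop}
\proof
$(a)$ Let $\e t\geq0$ and let $s$ lie between $0$ and $t$. Then $\s_{t-s}(x)\in N$ commutes with $h$, so $\s_t(x)$ commutes with $\s_s(h)$. By \eqref{dyson} it commutes with $\Gamma_t(h)$, and $(a)$ follows from (P2).

$(b)$ The state $\om_h$ is invariant under $\s^h$. So $\om_h(x)=\om_h(\s_t(x))$ for $x\in N$ and $\e t\geq0$, by $(a)$. As $\om_h$ is normal, the right hand side tends to $\om(x)$ when $\e t\to\infty$.

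$(c)$ Let $\mu$ be the spectral measure of $\log\D_M+k$ in the vector $\Om$, and $\mu_h$ that of $\log\D_\Psi+k$ in the vector $\Psi$. Their characteristic functions are
\[
\hat\mu(t)=\om(\Gamma_t(k)),\qquad \hat\mu_h(t)=\om_h(\Gamma^h_t(k))\ ,
\]
where $\Gamma^h_t(k)$ is the series \eqref{dyson} for $k$ formed with $\s^h$ instead of $\s$. If $\e t\geq0$, then $(a)$ shows that $\Gamma^h_t(k)=\Gamma_t(k)$ and that this operator lies in $N$. By $(b)$ we get $\hat\mu_h(t)=\hat\mu(t)$ for $\e t\geq0$, hence for all $t$ by complex conjugation. Thus $\mu_h=\mu$, and
\[
\|e^{(\log\D_\Psi+k)/2}\Psi\|^2=\int e^\lambda{\rm d}\mu_h(\lambda)=\int e^\lambda{\rm d}\mu(\lambda)=e^{c_M(k)}\ .
\]
Now apply (P3).
\endproof

\begin{Thm}\label{super}
If $N\subset M$ is a mixing half-sided inclusion, then for every normal state $\f$ of $M$
\[
S_{N'\cap M}(\f)+S_N(\f)\leq S_M(\f)\ .
\]
\end{Thm}
\proof
Put $B=N'\cap M$ and take selfadjoint $h\in B$, $k\in N$. By (P4), Prop.~\ref{shadow}$(c)$ and \eqref{mono},
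\begin{align*}
S_M(\f)&\geq\f(h+k)-c_M(h+k)\\
&=\big(\f(h)-c_M(h)\big)+\big(\f(k)-c_M(k)\big)\\
&\geq\big(\f(h)-c_B(h)\big)+\big(\f(k)-c_N(k)\big)\ .
\end{align*}
Take the suprema over $h$ and $k$ and use (P4) for $B$ and for $N$.
\endproof

\noindent{\it Remark.} Mixing cannot be omitted: if $N=M$ is abelian, the inequality would read $2S_M\leq S_M$.

\section{An operator inequality}\label{ineq}

\subsection{The perturbed $T$ operator}

Let $N\subset M$ be von Neumann algebras with $\Om$ cyclic and separating for both. A selfadjoint element of $N'\cap M$ may be used to perturb either $(M,\Om)$ or $(N',\Om)$. Given two such elements $h,h'$, we set
\[
T^{h,h'}_{M,N}\equiv\D_{M,h}^{1/2}\,\D_{N',h'}^{1/2}\ .
\]
Since $\D_{N'}=\D_N^{-1}$, for $h=h'=0$ this is the operator $T_{M,N}(1/2)$ of \cite{BDL}. The next statement is an instance of the monotonicity of relative modular operators; in finite dimensions an inequality of this type, with two independent states, was given by Lin, Kim and Hsieh \cite{LKH}.

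\begin{Prop}\label{T}
Suppose that $N\subset M$ and $M'\subset N'$ are both mixing half-sided inclusions. Then $\|T^{h,h'}_{M,N}\|\leq1$ for all selfadjoint $h,h'\in N'\cap M$. More precisely,
\begin{equation}\label{DD}
\D_{M,h}\leq\D_{N',h'}^{-1}
\end{equation}
in the sense of quadratic forms.
\end{Prop}
\proof
Put $\Psi=\D_{M,h}^{1/2}\Om$ and $\Psi'=\D_{N',h'}^{1/2}\Om$. The relative commutant of $M'$ in $N'$ is again $N'\cap M$. So Prop.~\ref{shadow}$(b)$, applied to each of the two inclusions, shows that $\Psi$ induces $\om$ on $N$ and that $\Psi'$ induces $\om$ on $M'$.

By the latter fact, $v:y\Om\mapsto y\Psi'$, $y\in M'$, extends to an isometry of $\H$. It commutes with $M'$, so $v\in M$, and $\Psi'=v\Om$.

Let $F$ be the closure of $y\Om\mapsto y^*\Psi'$, $y\in N'$. By (P1) its polar decomposition is $F=J\D_{N',h'}^{1/2}$, with $J$ anti-unitary. As usual in modular theory, $F^*$ is the closure of $x\Om\mapsto x^*\Psi'$, $x\in N$. Therefore $(F^*)^{-1}=J\D_{N',h'}^{-1/2}$ is the closure of $x\Psi'\mapsto x^*\Om$. In other words $N\Psi'$ is a core for $\D_{N',h'}^{-1/2}$ and
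\[
\|\D_{N',h'}^{-1/2}x\Psi'\|=\|x^*\Om\|,\qquad x\in N\ .
\]
On the other hand $x\Psi'=xv\Om$ with $xv\in M$. By (P1) this vector is in the domain of $\D_{M,h}^{1/2}$, and
\[
\|\D_{M,h}^{1/2}x\Psi'\|=\|v^*x^*\Psi\|\leq\|x^*\Psi\|=\|x^*\Om\|\ .
\]
Thus $\|\D_{M,h}^{1/2}\xi\|\leq\|\D_{N',h'}^{-1/2}\xi\|$ on a core for $\D_{N',h'}^{-1/2}$, and hence on its whole domain.
\endproof

\subsection{Translations with positive generator}\label{triple}

We now assume that:
\begin{itemize}
\item $\Om$ is cyclic and separating for the von Neumann algebra $M$;
\item $U(a)=e^{iaH}$, $a\in\R$, where $H\geq0$ and $\ker H=\mathbb C\Om$;
\item $U(a)MU(-a)\subset M$ for $a\geq0$.
\end{itemize}
Put $M_a=U(a)MU(-a)$ and $\D_a=\D_{M_a}=U(a)\D_0U(-a)$. By Borchers' theorem \cite{B},
\begin{equation}\label{bor}
\D_a^{it}U(s)\D_a^{-it}=U(e^{-2\pi t}s),\qquad a,s,t\in\R\ .
\end{equation}

\begin{Lemma}\label{mix}
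For $a<b$, both $M_b\subset M_a$ and $M_a'\subset M_b'$ are mixing half-sided inclusions.
\end{Lemma}
\proof
By \eqref{bor},
\[
\D_a^{it}M_b\D_a^{-it}=M_{a+e^{-2\pi t}(b-a)},\qquad \D_b^{-it}M_a'\D_b^{it}=M'_{b-e^{2\pi t}(b-a)}\ .
\]
The first algebra is contained in $M_b$ for $t\leq0$, and the second in $M_a'$ for $t\geq0$. Recall that $\D_b^{-1}$ is the modular operator of $M_b'$.

Also by \eqref{bor}, $\D_a^{it}$ rescales the spectrum of $H$. So $(\xi,\D_a^{it}\eta)=0$ for large $|t|$ whenever $\xi,\eta$ have compact spectral support in $(0,\infty)$. Such vectors are dense in $\Om^\perp$, so $\D_a^{it}$ converges weakly to the projection onto $\mathbb C\Om$ as $|t|\to\infty$. For $x\in M_a$ and $y,z\in M_a'$ it follows that
\[
(y\Om,\s_t(x)z\Om)=(z^*y\Om,\D_a^{it}x\Om)\longrightarrow\om(x)(y\Om,z\Om)\ .
\]
Hence $\s_t(x)\to\om(x)1$ weakly. The same argument applies to $M_b'$.
\endproof

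We arrive at our basic inequality. Adding the modular generators of two opposite half-spaces in order to produce the Hamiltonian is a device also used in \cite{BC,L}.

\begin{Thm}\label{op}
Let $a<b$ and let $h,h'$ be selfadjoint elements of $M_a\cap M_b'$. Then
\begin{equation}\label{opineq}
h+h'\leq2\pi(b-a)H+c_{M_a}(h)+c_{M_b'}(h')\ .
\end{equation}
\end{Thm}
\proof
By Lemma \ref{mix}, Prop.~\ref{T} applies to $M_b\subset M_a$. The operators in \eqref{DD} have logarithms
\begin{align*}
\log\D_{M_a,h}&=\log\D_a+h-c_{M_a}(h)\ ,\\
\log\D_{M_b',h'}^{-1}&=\log\D_b-h'+c_{M_b'}(h')\ .
\end{align*}
By Lemma \ref{dom} in the Appendix, there is a core ${\cal D}$ for $H$ on which both are defined and on which $\log\D_b-\log\D_a=2\pi(b-a)H$. The logarithm is operator monotone (Lemma \ref{log}), so \eqref{DD} gives \eqref{opineq} for expectation values in vectors of ${\cal D}$. Since $h$ and $h'$ are bounded, the inequality extends to the form domain of $H$.
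\endproof

\subsection{The entropy bound}

For a normal state $\f$ of $B(\H)$, we denote by $\f(H)\in[0,\infty]$ its mean energy.

\begin{Thm}\label{bek}
In the setting of Section \ref{triple}, let $a<b$ and let $B$ be a von Neumann subalgebra of $M_a\cap M_b'$. Then
\begin{equation}\label{hH}
h\leq\pi(b-a)H+c_B(h),\qquad h=h^*\in B\ ,
\end{equation}
and for every normal state $\f$ of $B(\H)$
\begin{equation}\label{SH}
S_B(\f)\leq\pi(b-a)\f(H)\ .
\end{equation}
\end{Thm}
\proof
By \eqref{mono}, both $c_{M_a}(h)$ and $c_{M_b'}(h)$ are at most $c_B(h)$. So \eqref{hH} is \eqref{opineq} with $h'=h$, divided by two. Evaluating it in the state $\f$ gives
\[
\f(h)-c_B(h)\leq\pi(b-a)\f(H)\ ,
\]
and by (P4) the supremum of the left hand side over $h$ is $S_B(\f)$.
\endproof

Note that the finiteness of $S_B(\f)$ is part of the conclusion.

\section{Conformal nets and entropy inequalities}\label{nets}

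Let $\A$ be a {\em local M\"obius covariant net} on $S^1$. Thus $I\mapsto\A(I)$ is an isotone family of von Neumann algebras on $\H$, indexed by the proper intervals, and algebras of disjoint intervals commute. The family is covariant under a positive energy unitary representation of ${\rm PSL}(2,\R)$. There is an invariant unit vector $\Om$, unique up to a phase and cyclic for the net.

We recall some standard consequences \cite{BGL,GF}. The vector $\Om$ is cyclic and separating for each $\A(I)$. Haag duality $\A(I)'=\A(I')$ holds. The modular group of $\A(I)$ is the group of dilations of $I$.

We identify $S^1\setminus\{-1\}$ with $\R$ through $e^{i\theta}\mapsto\tan(\theta/2)$. Let $H$ be the generator of translations and $H'$ its conjugate under the rotation by $\pi$. Both are positive and have kernel $\mathbb C\Om$, and the conformal Hamiltonian is $L_0=\frac12(H+H')$. Hence $M=\A(0,\infty)$ fulfils the assumptions of Section \ref{triple}, with
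\[
M_a=\A(a,\infty),\qquad M_a'=\A(-\infty,a),\qquad \A(a,b)\subset M_a\cap M_b'\ .
\]
We write $S_I$ and $c_I$ for $S_{\A(I)}$ and $c_{\A(I)}$. In this section $\f$ is a normal state of $B(\H)$.

\subsection{The Bekenstein bound and superadditivity}

\begin{Thm}\label{cft}
Let $\A$ be a local M\"obius covariant net.
\begin{itemize}
\item[$(a)$] If $I\subset\R$ is an interval of length $d_I$, then $S_I(\f)\leq\pi d_I\,\f(H)$.
\item[$(b)$] If $I_1,\dots,I_n$ are pairwise disjoint subintervals of an interval $I\subset S^1$, then $\sum_jS_{I_j}(\f)\leq S_I(\f)$.
\end{itemize}
\end{Thm}
\proof
Part $(a)$ is Theorem \ref{bek} with $B=\A(I)$.

For $(b)$, suppose first that $I_1,I_2$ are obtained by removing a point from $I$. By M\"obius covariance we may take $I=(0,\infty)$, $I_1=(0,1)$ and $I_2=(1,\infty)$. Then $\A(I_2)\subset\A(I)$ is a mixing half-sided inclusion by Lemma \ref{mix}, and its relative commutant contains $\A(I_1)$. So Theorem \ref{super} applies. The general case follows by cutting $I$ repeatedly and using monotonicity.
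\endproof

\subsection{Bounds by the conformal Hamiltonian}

\begin{Cor}\label{lsi}
If $I\subset S^1$ is an arc of length $\theta<2\pi$, then
\[
S_I(\f)\leq4\pi\tan(\theta/4)\,\f(L_0)\ .
\]
If $I$ is a semicircle, then $S_I(\f)+S_{I'}(\f)\leq4\pi\f(L_0)$.
\end{Cor}
\proof
Rotations commute with $L_0$, so we may assume that $I=(-R,R)$ with $R=\tan(\theta/4)$. The first claim follows from Theorem \ref{cft}$(a)$ and $H\leq2L_0$. For a semicircle we have $S_I(\f)\leq2\pi\f(H)$ and, after a rotation by $\pi$, $S_{I'}(\f)\leq2\pi\f(H')$. Add the two.
\endproof

By \cite[Sect.~3.1]{BDL}, the semigroup $e^{-sL_0}$ is, up to unitary factors, the embedding of $L^2(\A(I))$ into $L^2(\A(\tilde I))$ for $I\Subset\tilde I$. Corollary \ref{lsi} is a logarithmic Sobolev inequality for this semigroup in the sense of Gross \cite{G}, with a constant that is the same for all nets.

\subsection{Contraction of the entropy}

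Let $\ell=\ell(\tilde I,I)$ be the {\em inner distance} of an inclusion $I\Subset\tilde I$ \cite{BDL}. It is the M\"obius invariant that equals $\log(d_{\tilde I}/d_I)$ for concentric intervals of $\R$. If $\tilde I=(0,\infty)$ and $I=(a,b)$, then $a/b=\tanh^2(\ell/2)$, and so
\begin{equation}\label{cosh}
\cosh\ell=1+\frac{2a}{b-a}\ .
\end{equation}
The $L^2$-embedding just mentioned has norm at most $e^{-\ell}$ on $\Om^\perp$. We now prove an entropic counterpart. For this, and only for this, we need a formula conjectured by Wall.

\begin{Thm}\label{CFthm} {\rm \cite{CF}}
In the setting of Section \ref{triple}, let $\f$ be a vector state such that $\f(H)$, $S_{M_s}(\f)$ and $S_{M_s'}(\f)$ are finite for all $s\in\R$. Then, for almost every $s$,
\[
-\frac{\rm d}{{\rm d}s}S_{M_s}(\f)=2\pi\inf_\psi\psi(H)\ ,
\]
the infimum being over the vector states $\psi$ that agree with $\f$ on $M_s$.
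\end{Thm}

By Corollary \ref{lsi}, in a conformal net all these finiteness assumptions follow from $\f(L_0)<\infty$.

\begin{Cor}\label{sdpi}
Let $\f$ be a vector state with $\f(L_0)<\infty$. For all intervals $I\Subset\tilde I$,
\[
S_I(\f)\leq\frac{S_{\tilde I}(\f)}{\cosh\ell(\tilde I,I)}\ .
\]
\end{Cor}
\proof
The M\"obius group preserves the form domain of $L_0$. So we may assume that $\tilde I=(0,\infty)$ and $I=(a,b)$ with $0<a<b<\infty$. Put $S(s)=S_{M_s}(\f)$, a finite non-increasing function.

Let $0<s<a$. A state $\psi$ that agrees with $\f$ on $M_s$ agrees with it on $\A(I)$. So Theorem \ref{cft}$(a)$, applied to $\psi$, gives $S_I(\f)\leq\pi(b-a)\psi(H)$. By Theorem \ref{CFthm},
\[
-S'(s)\geq\frac{2}{b-a}\,S_I(\f)\qquad\text{for almost every } s\in(0,a)\ .
\]
Integrating, and using $S(a)\geq S_I(\f)$, we obtain
\[
S_{\tilde I}(\f)=S(0)\geq S(a)+\frac{2a}{b-a}S_I(\f)\geq\Big(1+\frac{2a}{b-a}\Big)S_I(\f)\ .
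\]
Now use \eqref{cosh}.
\endproof

For general relations between entropy contraction and hypercontractivity of quantum Markov semigroups, see \cite{GW}.

\subsection{On the constants}\label{const}

The constants in Theorem \ref{cft}$(a)$ and Corollary \ref{sdpi} are within a factor $2$ of the best possible ones, in every net with $\H\neq\mathbb C\Om$.

To see this let $I=(-R,R)$, so that $-\log\D_I=\pi RH-\frac\pi RH'$ on smooth vectors. Choose a non-scalar unitary $u\in\A(I)$ that is smooth under the M\"obius group; one may exponentiate a smeared selfadjoint element of a smaller interval. Let $\f$ be the state given by $u\Om$. Then $\f(H)>0$ and
\[
S_I(\f)=-(u\Om,\log\D_I\,u\Om)=\pi R\,\f(H)-\frac\pi R\,\f(H')\ .
\]
Shrinking $u$ towards the origin by a factor $\lambda$ multiplies $\f(H)$ by $\lambda^{-1}$ and $\f(H')$ by $\lambda$. As $\lambda\to0$, the ratio $S_I(\f)/\f(H)$ therefore tends to $\pi R=\pi d_I/2$. For a larger concentric interval $\tilde I$, the ratio $S_I(\f)/S_{\tilde I}(\f)$ tends to $d_I/d_{\tilde I}=e^{-\ell}$, while $1/\cosh\ell<2e^{-\ell}$.

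\section{The energy cost of information}\label{info}

A chiral net describes a one-way channel, and $\A(I)$ is the algebra of a receiver who listens during the time interval $I$. A sender chooses normal states $\f_1,\dots,\f_n$ with probabilities $q_1,\dots,q_n$. The average state is $\bar\f=\sum_iq_i\f_i$. By Holevo's bound \cite{OP}, the mutual information between the label $i$ and the outcome of any measurement in $\A(I)$ is at most
\[
\chi_I\equiv\sum_iq_i\,S\big(\f_i|_{\A(I)}\,\|\,\bar\f|_{\A(I)}\big)\ .
\]

\begin{Cor}\label{holevo}
If $I$ has duration $\tau$ and $E=\bar\f(H)$ is the mean energy of the signal, then
\[
\chi_I\leq\pi E\tau\ .
\]
In particular, at most $e^{\pi E\tau}$ states of mean energy at most $E$ can be perfectly distinguished by a measurement in $\A(I)$.
\end{Cor}
\proof
By Donald's identity \cite[Ch.~5]{OP} and Theorem \ref{cft}$(a)$,
\[
\chi_I+S_I(\bar\f)=\sum_iq_iS_I(\f_i)\leq\pi\tau\sum_iq_i\f_i(H)=\pi E\tau\ .
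\]
For $n$ perfectly distinguishable states, sent with equal probabilities, $\chi_I=\log n$.
\endproof

This is the limit proposed in \cite{Be2}. It does not depend on the number of species, and nothing is assumed about where or when the signal was prepared.

The operator form \eqref{hH} also shows that an event which is rare in the vacuum can be made likely only at a large cost in energy.

\begin{Cor}\label{rare}
For every non-zero projection $p\in\A(I)$,
\[
\log\frac1{\om(p)}\cdot p\ \leq\ \pi d_IH+\log2\ .
\]
Consequently every weak$^*$ limit of normal states with uniformly bounded mean energy is normal on $\A(I)$, for each bounded interval $I\subset\R$.
\end{Cor}
\proof
Take $h=\log(1/\om(p))\,p$ in \eqref{hH}. By \eqref{mono}, $c_I(h)\leq\log\om(e^h)=\log(2-\om(p))$.

If $\f$ is a limit of states of mean energy at most $E$, it follows that
\[
\f(p)\log\frac1{\om(p)}\leq\pi d_IE+\log2\ .
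\]
So $\f(p_\alpha)\to0$ for every net of projections $p_\alpha\in\A(I)$ decreasing to $0$. Thus $\f$ is completely additive on $\A(I)$, hence normal.
\endproof

Local normality of such limits is usually derived from a compactness or nuclearity condition. Here none is needed.

\section{Nets on Minkowski spacetime}\label{Mink}

\subsection{Theories obeying Huygens' principle}

Let $\O\mapsto\A(\O)$ be a translation covariant net of von Neumann algebras on $\R^{d+1}$. We assume that the Hamiltonian $H$ is positive with $\ker H=\mathbb C\Om$, and that $\Om$ is cyclic for the algebra of every double cone. We say that {\em Huygens' principle} holds if the algebras of timelike separated regions commute. Put
\[
\O_R=\{x:|x_0|+|{\mathbf x}|<R\}\ .
\]

\begin{Thm}\label{huy}
If Huygens' principle holds, then for every normal state $\f$ of $B(\H)$ and every $R>0$
\[
S_{\A(\O_R)}(\f)\leq2\pi R\,\f(H)\ .
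\]
\end{Thm}
\proof
Let $V_\pm$ be the open forward and backward light cones, and $e_0$ the unit vector of the time axis. Let $M$ be generated by the algebras of the double cones contained in $V_+$. Then $\Om$ is cyclic for $M$. It is also separating, because $M'$ contains the algebras of the double cones in $V_-$. Positive time translations map $M$ into itself. So we are in the setting of Section \ref{triple}.

Now $\O_R=(V_+-Re_0)\cap(V_-+Re_0)$, and $V_-+Re_0$ is timelike to $V_++Re_0$. Hence $\A(\O_R)\subset M_{-R}\cap M_R'$, and Theorem \ref{bek} applies with $b-a=2R$.
\endproof

The theorem covers the free electromagnetic field in four spacetime dimensions, the free massless scalar field for odd $d\geq3$, and any number of copies of these. Their commutator functions are supported on the light cone. The passage to the time axis follows \cite[Sect.~8.2]{BDL} and \cite{HiL}, but conformal covariance is not used here. Corollaries \ref{holevo} and \ref{rare} hold in this setting too, with $\tau=d_I=2R$ and the same proofs.

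\subsection{A theory in which the bound fails}\label{fail}

\begin{Prop}
For the free massless scalar field on $\R^{2+1}$ there is no constant $C$ such that $S_{\A(\O_1)}(\f)\leq C\f(H)$ for all normal states $\f$.
\end{Prop}
\proof
Let $f\in C_c^\infty(\R^2)$ be real and equal to $1$ on the unit disc. Let $\f_f$ be the coherent state with Cauchy data $(f,0)$. On $\A(\O_1)$ it is the vacuum with the field shifted by $1$. So $S_{\A(\O_1)}(\f_f)$ is strictly positive and independent of $f$.

The energy is $\f_f(H)=\frac12\int|\nabla f|^2$. It can be made arbitrarily small, by smoothing the function that decreases from $1$ to $0$ linearly in $\log|{\mathbf x}|$ over $1\leq|{\mathbf x}|\leq L$, and letting $L\to\infty$.
\endproof

Thus, unlike the bound for localized states, the bound for arbitrary states is not a consequence of locality and positivity of the energy alone.

\section{Appendix}

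\subsection{Logarithms of unbounded operators}

\begin{Lemma}\label{log}
Let $A,B$ be positive, non-singular, selfadjoint operators with $A\leq B$ as quadratic forms. If $\xi$ is in the domains of $\log A$ and $\log B$, then $(\xi,\log A\,\xi)\leq(\xi,\log B\,\xi)$.
\end{Lemma}
\proof
For $t>0$,
\[
\log t=\int_0^\infty\Big(\frac1{1+s}-\frac1{t+s}\Big){\rm d}s\ ,
\]
and the absolute value of the integrand has integral $|\log t|$. By the spectral theorem and Fubini's theorem,
\[
(\xi,\log A\,\xi)=\int_0^\infty\Big(\frac{\|\xi\|^2}{1+s}-(\xi,(A+s)^{-1}\xi)\Big){\rm d}s\ ,
\]
and likewise for $B$. It remains to use that $A\leq B$ implies $(B+s)^{-1}\leq(A+s)^{-1}$.
\endproof

\subsection{Differentiating the commutation relations}

\begin{Lemma}\label{dom}
In the setting of Section \ref{triple}, let ${\cal D}$ be the intersection of the domains of $H$ and $\log\D_0$. Then ${\cal D}$ is a core for $H$. For every $a\in\R$ it is contained in the domain of $\log\D_a$, and
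\[
\log\D_a=\log\D_0+2\pi aH\qquad\text{on }{\cal D}\ .
\]
\end{Lemma}
\proof
By \eqref{bor}, $\D_a^{it}=U(a)\D_0^{it}U(-a)=U(s_t)\D_0^{it}$ with $s_t=a(1-e^{-2\pi t})$. For $\xi\in{\cal D}$,
\[
\frac{\D_a^{it}\xi-\xi}{t}=U(s_t)\,\frac{\D_0^{it}\xi-\xi}{t}+\frac{U(s_t)\xi-\xi}{t}\ \longrightarrow\ i\log\D_0\,\xi+2\pi iaH\xi
\]
as $t\to0$. This proves the statement on the domain and the formula.

Since $\log\D_{-a}=U(-a)\log\D_0\,U(a)$, it follows that ${\cal D}$ is invariant under $U$. It is dense, because it contains the smooth vectors for the representation of the $ax+b$ group generated by $U(s)$ and $\D_0^{it}$. A dense $U$-invariant subspace of the domain of $H$ is a core for $H$.
\endproof

\section{Concluding comments}

We have not determined the best constant in \eqref{main}. By Section \ref{const} it lies between $\pi R$ and $2\pi R$. In passing from Theorem \ref{op} to Theorem \ref{bek} we compared the partition functions of two half-lines with that of their intersection by monotonicity alone, and an improvement might be sought at this step.

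Our proof also does not reach massive or interacting theories in three space dimensions. There a static perturbation is surrounded by a field that extends to infinity, so that Proposition \ref{shadow}$(b)$ has no exact analogue. The example in Section \ref{fail} shows that an extension to such theories would have to use the dimension of space or the presence of a mass.

\end{document}
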